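\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problem}{Open Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pin}{\mathcal{P}}
\newcommand{\Ca}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sharp mass quantization and best pinching constants]
{Sharp mass quantization and best pinching constants for singular Liouville type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the masses which can concentrate at a point along sequences of solutions of
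\[
-\Delta u=|x|^{2\alpha}K(x)e^{u},\qquad \alpha>-1,
\]
when the potential is only known to satisfy $0<a\le K\le b$, with $a<b$. For $\alpha=0$ they fill exactly the intervals
\[
\big[4\pi N(1+\sqrt{a/b}),\,4\pi N(1+\sqrt{b/a})\big],\qquad N=1,2,\dots
\]
This is the sharp form of the Li--Shafrir quantization theorem for measurable potentials. We also compute the best pinching constant of the sphere with any number of conical singularities of arbitrary angles. Both results come from one inequality, which contains the total curvature bounds of Chen--Lin and Bartolucci and the angle constraints of Mondello--Panov.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the equation
\begin{equation}\label{L}
-\Delta u=|x|^{2\alpha}K(x)e^{u}\qquad\text{in }\Omega,
\end{equation}
where $\alpha>-1$, the domain $\Omega\subset\R^2$ contains the origin, and $K$ is a measurable function with
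\begin{equation}\label{K}
0<a\le K(x)\le b<+\infty .
\end{equation}
The equation is understood in the sense of distributions, with $u$ and the right hand side locally integrable. By \cite{BM}, solutions are continuous, and they belong to $W^{2,p}_{loc}$ for every finite $p$ away from the origin. The integral of the right hand side is called the \emph{mass}. Suprema and infima of $K$ are always essential ones.

Equation \eqref{L} says that the metric $\frac12|x|^{2\alpha}e^u|dx|^2$ has Gaussian curvature $K$ and a conical singularity of angle $2\pi(1+\alpha)$ at the origin (\cite{Tr}). It also describes point vortices in statistical mechanics (\cite{CLMP}) and self-dual vortices in gauge theory (\cite{BT}).

\medskip

We begin with what is known for $\alpha=0$. Brezis and Merle (\cite{BM}) asked whether a Harnack type inequality
\begin{equation}\label{supinf}
\sup_A u+C_1\inf_\Omega u\le C_2,\qquad A\Subset\Omega,
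\end{equation}
holds, and whether the mass which concentrates at a blow-up point is quantized. Shafrir (\cite{Sh}) proved \eqref{supinf}. With its help, Li and Shafrir (\cite{LS}) showed that the mass is a multiple of $8\pi$ if the potentials converge uniformly to a continuous function. Every multiple occurs (\cite{Ch}).

The first question has since received sharp answers, also for discontinuous potentials. One can take $C_1=1$ for Lipschitz potentials (\cite{BLS}). Chen and Lin (\cite{CL}) obtained $C_1=\sqrt\sigma$ under the condition
\begin{equation}\label{CLcond}
\frac{K(x)}{K(y)}\le\sigma+\frac{B}{|\log|x-y||}\qquad\text{for }|x-y|\text{ small}.
\end{equation}
Under the same condition, Cosentino (\cite{Co}) proved \eqref{supinf} for $\alpha\in(-1,0)$ and any $C_1>\sqrt\sigma$. The case of $\alpha>0$ and Lipschitz potentials has just been settled in \cite{BC}. The coefficient in \cite{CL} and \cite{Co} is dictated by the least mass of a solution of \eqref{L}, \eqref{K} in the whole plane. For $\alpha\in(-1,0]$ this least mass is
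\begin{equation}\label{least}
4\pi(1+\alpha)\big(1+\sqrt{a/b}\big),
\end{equation}
by \cite{CL} and \cite{Ba}, where it is derived from isoperimetric inequalities.

As far as we know, the second question has remained open for such potentials: it was not known which masses above \eqref{least} occur. We answer it for every $\alpha>-1$. For $\sigma\ge1$ let
\[
I_\sigma=\Big[4\pi\big(1+\tfrac1{\sqrt\sigma}\big),\,4\pi\big(1+\sqrt\sigma\big)\Big],\qquad wI_\sigma=\{wm:\ m\in I_\sigma\},
\]
and
\[
\M(\alpha,\sigma)=\bigcup_{N=1}^\infty NI_\sigma\ \cup\bigcup_{w\in\alpha+\Z,\ w>0}\Big(wI_\sigma\cap\big(4\pi(1+\alpha),+\infty\big)\Big).
\]

\begin{theorem}\label{thm:mass}
Let $\alpha>-1$ and $\sigma\ge1$. Let $u_n$ solve \eqref{L} with potentials $K_n$ which satisfy \eqref{K} and
\begin{equation}\label{osc}
\lim_{r\to0}\ \limsup_{n\to\infty}\ \frac{\sup_{B_r}K_n}{\inf_{B_r}K_n}\le\sigma .
\end{equation}
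Assume that the measures $\mu_n=|x|^{2\alpha}K_ne^{u_n}dx$ converge weakly to a Radon measure $\mu$ in $\Omega$. Then
\[
\mu(\{0\})\in\{0\}\cup\M(\alpha,\sigma).
\]
Conversely, if $\Omega$ is bounded and $m\in\M(\alpha,\sigma)$, there are solutions with $1\le K_n\le\sigma+o(1)$ and $\mu_n\rightharpoonup m\delta_0$. If $\sigma>1$, one can require $1\le K_n\le\sigma$.
\end{theorem}

Condition \eqref{osc} always holds with $\sigma=b/a$, and it follows from \eqref{CLcond} when the latter is uniform in $n$. Nothing is assumed about the boundary values of $u_n$. The Li--Shafrir theorem is the case $\alpha=0$, $\sigma=1$. Earlier quantization results for $\alpha\ne0$, with regular potentials, are in \cite{Ta} and \cite{BMo}.

\begin{corollary}\label{cor:entire}
If a solution of \eqref{L}, \eqref{K} in $\R^2$ has finite mass $m$, then $m\in\M(\alpha,b/a)$. Conversely, every $m>4\pi(1+\alpha)$ which is interior to one of the intervals $wI_{b/a}$, with $0<w\in\Z\cup(\alpha+\Z)$, is the mass of such a solution.
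\end{corollary}

For $\alpha\le0$ the minimum of $\M(\alpha,b/a)$ is \eqref{least}. For $\alpha=0$ there is a gap between the $N$-th interval and the next one if and only if $a/b>N^2/(N+1)^2$. In particular, gaps between the intervals exist precisely when the curvature is \emph{strictly $\frac14$-pinched}.

\medskip

Our second result is the geometric counterpart of Theorem \ref{thm:mass}. Let $\ba=(\alpha_1,\dots,\alpha_d)\in(-1,+\infty)^d$. A \emph{conical metric with orders $\ba$} is a conformal metric $g$ on $\Sp$, together with distinct points $p_1,\dots,p_d$, with the following property. In a conformal coordinate centered at any point $p$ we have $g=\frac12|x|^{2\alpha}e^u|dx|^2$, where $u$ is a continuous solution of \eqref{L} with $K\in L^\infty$. Here $\alpha=\alpha_j$ if $p=p_j$, and $\alpha=0$ otherwise. The Gauss--Bonnet formula reads
\[
\int_{\Sp}K\,dA_g=2\pi\chi,\qquad \chi:=2+\sum_{j}\alpha_j .
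\]
For $\chi>0$, the \emph{best pinching constant} $\Pin(\ba)$ is the supremum of $\inf K/\sup K$ over all conical metrics of positive curvature with orders $\ba$. The points $p_j$ are not prescribed.

Thurston (\cite{Th}) asked for this constant for the teardrop and spindle orbifolds. Bartolucci (\cite{Ba}), building on \cite{CL}, found it for one or two singularities of angle less than $2\pi$. For general $\ba$ the known results concern constant curvature. Put
\[
D(\ba)=\min\Big\{\sum_j|\alpha_j-k_j|:\ k\in\Z^d,\ \sum_jk_j\text{ odd}\Big\},\qquad
\delta(\ba)=\big(1-D(\ba)\big)_+ .
\]
Mondello and Panov (\cite{MP1}) proved that a conical metric with $K\equiv1$ can exist only if $D(\ba)\ge1$, and that it does exist if $\chi>0$ and $D(\ba)>1$. Angles less than $2\pi$ had been treated in \cite{Tr} and \cite{LT}.

\begin{theorem}\label{thm:pinch}
Let $\ba\in(-1,+\infty)^d$ with $\chi>0$, and let $\delta=\delta(\ba)$. Then $\delta<\chi$ and
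\[
\Pin(\ba)=\Big(\frac{\chi-\delta}{\chi+\delta}\Big)^2 .
\]
The supremum is the same for metrics which are smooth away from the points $p_j$.
\end{theorem}

On closed orientable surfaces of positive genus, the Gauss--Bonnet condition alone guarantees a metric of curvature $1$ with the given angles (\cite{MP2}). So the best pinching constant is now known for all closed orientable surfaces and all angles.

Both theorems rest on the following inequality, in which $K$ may vanish or change sign.

\begin{theorem}\label{thm:angle}
Let $g$ be a conical metric with orders $\ba$ and $\chi>0$. For any $0<a\le b$,
\begin{equation}\label{angle}
\delta(\ba)\le\frac{\sqrt b-\sqrt a}{\sqrt b+\sqrt a}\,\chi+\frac1\pi\int_{\Sp}\dist\big(K,[a,b]\big)\,dA_g .
\end{equation}
\end{theorem}

We now describe the proofs, which use no rearrangement. We take a vector field which is locally the gradient of a solution of $\Delta_g\psi=1$, and we allow it to have poles. If $a\le K\le b$, a suitable function $U$ of its length satisfies $\Delta_gU\ge K$. Integrating, we bound $\chi$ by the total order of the poles. We then make this order small by writing the field as a Cauchy transform of the area measure, weighted by an orthogonal polynomial.

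The function $U$ is a $P$-function for the torsion equation, in the tradition of \cite{We} and \cite{Spe}. The polynomial is a Pad\'e denominator. The dimension count which produces it is the analogue of the one which produces a destabilizing subbundle of a parabolic bundle; see \cite{Bi}, and \cite{dBP} for the link with spherical metrics.

For Theorem \ref{thm:mass}, we split the concentrating mass into finitely many clusters. Each cluster is closed up to a sphere by a flat piece of small area which carries auxiliary conical points. This is why \eqref{angle} is needed with an error term and with arbitrarily many singularities.

\medskip

Section \ref{sec:angle} contains the proof of Theorem \ref{thm:angle}, Section \ref{sec:pinch} that of Theorem \ref{thm:pinch}, and Section \ref{sec:mass} those of Theorem \ref{thm:mass} and Corollary \ref{cor:entire}. Section \ref{sec:rem} collects some remarks. In Section \ref{sec:ex} we give an example and deduce a Harnack inequality for the mean field equation. Three elementary lemmas are proved in the Appendix.

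\section{The angle inequality}\label{sec:angle}

In proving Theorem \ref{thm:angle} we may assume that $\delta=\delta(\ba)>0$. Replacing $g$ by $bg$, we may also assume that $b=1$ and $a=s^2$ with $s\in(0,1]$.

Fix $k\in\Z^d$ and $N\in\Z$ such that
\begin{equation}\label{kN}
\sum_j|\alpha_j-k_j|=1-\delta,\qquad\sum_jk_j=2N-1 .
\end{equation}
Then $2N-1\ge\chi-3>-3$, so $N\ge0$. Since $2x_+=x+|x|$, we have
\begin{equation}\label{count}
N+\sum_j(\alpha_j-k_j)_+=\frac{\chi-\delta}2 .
\end{equation}

Identify $\Sp$ with $\C\cup\{\infty\}$ so that no $p_j$ is at infinity, and write $g=e^{2\varphi}|dz|^2$. Away from the points $p_j$ we have $\varphi\in W^{2,p}_{loc}$ for every finite $p$, and $-\Delta\varphi=Ke^{2\varphi}$. Moreover, $e^\varphi$ is comparable to $|z-p_j|^{\alpha_j}$ near $p_j$, and to $|z|^{-2}$ near infinity.

\subsection{A field with few poles}

\begin{lemma}\label{lem:field}
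There exist a finite set $Z\supset\{p_1,\dots,p_d,\infty\}$, numbers $\gamma_q\ge0$ for $q\in Z$, and a function $\xi\in C^2(\C\setminus Z,\C)$ such that
\[
\partial_{\bar z}\xi=\tfrac12e^{2\varphi}\quad\text{in }\C\setminus Z,\qquad\sum_{q\in Z}\gamma_q=\frac{\chi-\delta}{2},
\]
and $T:=|\xi|e^{-\varphi}=O(|\zeta|^{-\gamma_q})$ in a local coordinate $\zeta$ centered at $q$, for each $q\in Z$.
\end{lemma}

\begin{proof}
Let $\Pi(z)=\prod_j(z-p_j)^{k_j}$. For a polynomial $Q$ of degree at most $N$, put
\[
F=\frac{Q\,e^{2\varphi}}{2\,\Pi}.
\]
Near $p_j$ we have $F=O(|z-p_j|^{2\alpha_j-k_j})$, and $2\alpha_j-k_j=\alpha_j+(\alpha_j-k_j)>-2$. Near infinity, $F=O(|z|^{-N-3})$. Hence $z^lF\in L^1(\C)$ for $0\le l\le N$. The $N$ linear conditions
\[
\int_\C z^lF=0,\qquad 0\le l\le N-1,
\]
on the $N+1$ coefficients of $Q$ have a solution $Q\ne0$. With this choice we define
\[
\xi=\frac{\Pi}{Q}\,\Ca F,\qquad\text{where}\quad\Ca F(z)=\frac1\pi\int_\C\frac{F(y)}{z-y}\,dy .
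\]
Let $Z$ consist of the points $p_j$, the zeros of $Q$ and $\infty$. Since $\partial_{\bar z}\Ca F=F$, we have $\partial_{\bar z}\xi=\frac12e^{2\varphi}$ outside $Z$. By elliptic regularity, $\xi\in W^{3,p}_{loc}\subset C^2$ there.

By Lemma \ref{lem:cauchy}, near $p_j$ and with $r=|z-p_j|$,
\[
|Q|\,T=|\Pi|\,|\Ca F|\,e^{-\varphi}\le C\big(r^{k_j-\alpha_j}+r^{1+\alpha_j}|\log r|\big)\le Cr^{-(\alpha_j-k_j)_+}.
\]
By the same lemma, $\Ca F=O(|z|^{-N-1})$ at infinity, so that $|Q|\,T=O(|z|^N)$.

We can therefore take $\gamma_\infty=N-\deg Q$. For finite $q$ we let $\gamma_q$ be the order of vanishing of $Q$ at $q$, increased by $(\alpha_j-k_j)_+$ if $q=p_j$. The sum of these numbers is \eqref{count}.
\end{proof}

\subsection{A differential inequality}

Define on $[0,1+\frac1s]$
\[
R(A)=1-\kappa(A)(A-1)^2,\qquad
\kappa(A)=\begin{cases}1,&A\le1,\\ s^2,&A>1.\end{cases}
\]
The function $R$ is concave and of class $C^1$, and it vanishes at both endpoints. In particular $R\ge AR'$. Hence
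\[
t=\log A-\tfrac12\log R(A)
\]
is a $C^1$ diffeomorphism of $(0,1+\frac1s)$ onto $\R$. Its inverse $A=A(t)$ satisfies
\begin{equation}\label{Aid}
A^2e^{-2t}=R(A),\qquad \frac1{A'}=\frac1A-\frac{R'(A)}{2R(A)}>0 .
\end{equation}
For $t\le0$ we have $A(t)=2e^{2t}/(1+e^{2t})$. The function $\Psi(t)=\int_{-\infty}^tA$ is thus of class $C^2$, and
\begin{equation}\label{Psi}
\Psi(t)=\log(1+e^{2t})\ \text{ for }t\le0,\qquad \Psi(t)\le\log2+\big(1+\tfrac1s\big)t_+\ \text{ for all }t .
\end{equation}

\begin{lemma}\label{lem:P}
The function $U=\Psi(\log T)$, extended by $0$ where $T=0$, belongs to $W^{2,p}_{loc}(\Sp\setminus Z)$ for every finite $p$. With $A=A(\log T)$, it satisfies almost everywhere
\begin{equation}\label{Pineq}
\Delta_gU\ \ge\ K+(A-1)\big(K-\kappa(A)\big)\ \ge\ K-\tfrac1s\dist\big(K,[s^2,1]\big).
\end{equation}
\end{lemma}

\begin{proof}
The regularity is clear where $\xi\neq0$. Near a zero of $\xi$ it follows from $U=\log(1+|\xi|^2e^{-2\varphi})$. The zero set of $\xi$ has measure zero, because $\partial_{\bar z}\xi$ never vanishes. So we can work where $\xi\ne0$.

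Let $t=\log T=\log|\xi|-\varphi$. The equation for $\xi$ gives
\[
2t_z=\frac{\xi_z}{\xi}+\frac{e^{2\varphi}}{2\bar\xi}-2\varphi_z ,
\]
and therefore
\[
\Delta\log|\xi|=4\re\,\partial_z\Big(\frac{e^{2\varphi}}{2\xi}\Big)
=2e^{2\varphi}\re\frac{2\varphi_z-\xi_z/\xi}{\xi}
=\frac{e^{4\varphi}}{|\xi|^2}-4e^{2\varphi}\re\frac{t_z}{\xi}.
\]
Since $|\nabla t|_g=2e^{-\varphi}|t_z|$, we obtain
\begin{equation}\label{tineq}
\Delta_gt\ge K+e^{-2t}-2e^{-t}|\nabla t|_g .
\end{equation}
Completing the square and using \eqref{Aid}, we find
\begin{align*}
\Delta_gU&=A\,\Delta_gt+A'|\nabla t|_g^2\ \ge\ AK+Ae^{-2t}-\frac{A^2e^{-2t}}{A'}\\
&=AK+\frac{R(A)}A-R(A)\Big(\frac1A-\frac{R'(A)}{2R(A)}\Big)\\
&=AK+\tfrac12R'(A)=K+(A-1)\big(K-\kappa(A)\big).
\end{align*}
If $0<A\le1$, the last term is at least $-(K-1)_+$. If $1<A<1+\frac1s$, it is at least $-\frac1s(s^2-K)_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:angle}]
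By Lemma \ref{lem:field} and \eqref{Psi}, near each $q\in Z$ we have
\[
U\le\big(1+\tfrac1s\big)\gamma_q\log\frac1{|\zeta|}+C .
\]
Let $E$ denote the integral in \eqref{angle}. Lemma \ref{lem:P}, Lemma \ref{lem:int} and the Gauss--Bonnet formula give
\[
2\pi\chi-\frac Es\le2\pi\big(1+\tfrac1s\big)\sum_q\gamma_q=\pi\big(1+\tfrac1s\big)(\chi-\delta).
\]
This means that $\delta\le\frac{1-s}{1+s}\chi+\frac{E}{\pi(1+s)}$, which implies \eqref{angle}.
\end{proof}

\section{The best pinching constant}\label{sec:pinch}

Here we construct metrics which almost saturate \eqref{angle}. Let $g_0$ be the round metric of the unit sphere, $\Delta_0$ its Laplacian and $|x-y|$ the chordal distance. Put
\begin{equation}\label{W}
W(x)=\prod_j|x-p_j|^{2\alpha_j},\qquad G\nu(x)=-\frac1{2\pi}\int_{\Sp}\log|x-y|\,\nu(y)\,dA_{g_0}(y).
\end{equation}
The operator $G$ is bounded from $L^q(\Sp)$ to $C^0(\Sp)$ for every $q>1$, and $-\Delta_0G\nu=\nu-\frac1{4\pi}\int\nu$.

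The conical metrics with orders $\alpha_j$ at $p_j$ are the metrics $We^ug_0$ with $u$ continuous and
\[
-\Delta_0u+\chi=2KWe^u,\qquad K\in L^\infty .
\]
Consequently, if $\nu/W$ is bounded and $\int\nu=4\pi\chi$, then
\begin{equation}\label{gnu}
g_\nu=We^{G\nu}g_0\quad\text{is a conical metric of curvature}\quad K_\nu:=\frac{\nu}{2We^{G\nu}} .
\end{equation}

Adding or removing zero entries of $\ba$ does not change $\Pin(\ba)$. We need two further operations. The first splits a conical point; for constant curvature, surgeries of this kind are used in \cite{MP1}.

\begin{lemma}\label{lem:split}
Let $\ba'$ be obtained from $\ba$ by replacing the entries $\alpha_j$, $j\in J$, with their sum $\alpha_J$, and assume that $\alpha_J>-1$. Then $\Pin(\ba)\ge\Pin(\ba')$. Moreover, $\Pin(\ba)$ can be approached by metrics which are smooth away from the conical points.
\end{lemma}

\begin{proof}
Let $We^ug_0$ have orders $\ba'$ and curvature $a\le K\le b$. Take a coordinate $z$ centered at the point of order $\alpha_J$. Replace this point with the points $z=\varepsilon y_j$ of orders $\alpha_j$, $j\in J$, where the $y_j$ are fixed and distinct and $|y_j|\le1$. Let $W_\varepsilon$ be the new weight.

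Fix $q>1$ close to $1$. The integral of $W_\varepsilon^q$ over $\{|z|\le2\varepsilon\}$ is $O(\varepsilon^{2+2q\alpha_J})$, while $W_\varepsilon\le CW$ elsewhere. Hence $W_\varepsilon\to W$ in $L^q$.

Let $H_\varepsilon$ be a mollification of $H=2Ke^u$. Since $u$ is continuous,
\[
2a-o(1)\le H_\varepsilon e^{-u}\le2b+o(1).
\]
Put $\nu_\varepsilon=c_\varepsilon H_\varepsilon W_\varepsilon$, where $c_\varepsilon\to1$ is chosen so that $\int\nu_\varepsilon=4\pi\chi$. Then $\nu_\varepsilon\to HW$ in $L^q$, so $G\nu_\varepsilon-u$ converges uniformly to a constant. By \eqref{gnu}, $\inf K_{\nu_\varepsilon}/\sup K_{\nu_\varepsilon}\ge a/b-o(1)$.

The metrics $g_{\nu_\varepsilon}$ are smooth away from the conical points. Taking $W_\varepsilon=W$ gives the last assertion.
\end{proof}

The second operation concentrates the curvature at some of the points $p_j$. It uses the usual superposition of bubbles (see for instance \cite{BP}), with the radial extremals of \cite{CL} and \cite{Ba} as profiles.

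\begin{lemma}\label{lem:conc}
Let $W$ be as in \eqref{W}, let $1\le r\le d$ and $\tau>0$, and put $\beta_i=1+\alpha_i$. For small $\lambda>0$ there are densities $\nu_\lambda>0$, with $\nu_\lambda/W$ bounded and $\int\nu_\lambda=4\pi(1+\tau)\sum_{i\le r}\beta_i$, such that as $\lambda\to0$
\[
\nu_\lambda\rightharpoonup4\pi(1+\tau)\sum_{i\le r}\beta_i\delta_{p_i},\qquad
\frac{\inf K_{\nu_\lambda}}{\sup K_{\nu_\lambda}}\to\min\{\tau^2,\tau^{-2}\}.
\]
\end{lemma}

\begin{proof}
Let $\omega(t)=1$ for $t\le0$ and $\omega(t)=\tau$ for $t>0$, and define
\begin{equation}\label{h}
h(t)=t+2\log\cosh\big(\tfrac12\omega(t)t\big).
\end{equation}
Then $h\in C^{1,1}(\R)$ and $h''=\frac12\omega^2e^{t-h}\le C\min\{e^t,e^{-\tau t}\}$. Moreover $h(-\infty)=-\log4$, and $h(t)=(1+\tau)t-\log4+O(e^{-\tau t})$ as $t\to+\infty$.

For $i\le r$ let $z$ be the stereographic coordinate centered at $p_i$, so that $|x-p_i|^2=4|z|^2/(1+|z|^2)$. For a large number $L_i$, put $t_i=2\beta_i\log|z|+L_i$ and
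\begin{gather*}
u_i=-h(t_i)+(1+\tau)L_i-\log4+(1+\tau)\beta_i\log\frac{1+|z|^2}4,\\
\nu_i=\beta_i^2\,\frac{(1+|z|^2)^2}{|z|^2}\,h''(t_i).
\end{gather*}
The function $u_i$ is continuous on $\Sp$ and $-\Delta_0u_i=\nu_i-(1+\tau)\beta_i$. Let $u=\sum u_i$ and $\nu=\sum\nu_i$. Then $u-G\nu$ is constant, and $\nu$ has the required integral.

Fix small disjoint closed disks $D_i$ centered at $p_i$, $i\le r$, containing no other $p_j$. We have
\begin{align*}
u_i&=-2(1+\tau)\beta_i\log|x-p_i|+O(e^{-\tau L_i})&&\text{outside }D_i,\\
\nu_i&=e^{-\tau L_i}\,\omega(t_i)^2\,f_i(x)\,|x-p_i|^{2\alpha_i}e^{u_i}&&\text{in }D_i,\\
We^u&=\big(1+O(\max_le^{-\tau L_l})\big)\,\tilde f_i(x)\,|x-p_i|^{2\alpha_i}e^{u_i}&&\text{in }D_i,
\end{align*}
where $f_i$ and $\tilde f_i$ are smooth, positive and independent of $L_1,\dots,L_r$.

Choose $L_i$ so that $e^{-\tau L_i}f_i(p_i)=\lambda\tilde f_i(p_i)$. Let $K_*=\omega(t_i)^2$ in $D_i$ and $K_*=\tau^2$ elsewhere, and put $\nu'=\lambda K_*We^u$. Then
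\[
\nu'=\big(1+O(|x-p_i|)+O(\lambda)\big)\nu_i\qquad\text{in }D_i .
\]
The integral of $\nu'$ outside $\bigcup D_i$ is $O(\lambda)$. The integral of $\nu_i$ over $\{|z|>\rho\}$ is $O(\lambda\rho^{-2\tau\beta_i})$. Taking for $\rho$ a small power of $\lambda$, we conclude that $\|\nu'-\nu\|_{L^1}=O(\lambda^c)$ for some $c>0$.

Let $\nu_\lambda$ be the multiple of $\nu'$ which has the same integral as $\nu$. Then $\|\nu_\lambda-\nu\|_{L^1}=O(\lambda^c)$ as well, which proves the weak convergence. By the bound on $h''$, there is $p>1$ such that the $L^p$ norms of $\nu$ and $\nu_\lambda$ are $O(\lambda^{-C})$. By interpolation, $\nu_\lambda-\nu\to0$ in $L^q$ for some $q>1$. Thus $G\nu_\lambda-G\nu\to0$ uniformly, and $K_{\nu_\lambda}$ is a constant multiple of $(1+o(1))K_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pinch}]
If $D(\ba)>1$, then $\delta=0$, and $\Pin(\ba)=1$ by the existence theorem of \cite{MP1} quoted in the Introduction.

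Assume that $D(\ba)\le1$ and choose $k$ and $N$ as in \eqref{kN}. As before, $N\ge0$ and \eqref{count} holds. Let $J=\{j:\alpha_j>k_j\}$ and let $J'$ be its complement. We write $\alpha_J$ and $k_J$ for the sums over $J$, and similarly for other sets of indices. Since $\alpha_j>-1$, we have $k_j\ge-1$ for all $j$, and $k_j\ge0$ for $j\in J'$. By \eqref{count},
\[
w_-:=\frac{\chi-\delta}2=N+\alpha_J-k_J,\qquad w_+:=\frac{\chi+\delta}2=N+1+\alpha_{J'}-k_{J'} .
\]
If $N=0$, some $k_j$ equals $-1$, and then $J\ne\emptyset$. Hence $w_->0$ in every case, that is, $\delta<\chi$. For a metric with $a\le K\le b$, inequality \eqref{angle} is equivalent to $\sqrt{a/b}\le w_-/w_+$. So $\Pin(\ba)\le(w_-/w_+)^2$.

For the opposite inequality it is enough to find disjoint sets of indices $J_1,\dots,J_r$, some of which may be empty, such that
\begin{equation}\label{groups}
\alpha_{J_i}>-1\ \text{ for all }i,\qquad w:=\sum_{i=1}^r(1+\alpha_{J_i})\in\{w_-,w_+\}.
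\end{equation}
Indeed, merge each $J_i$ into one point of order $\alpha_{J_i}$; an empty set gives a new point of order $0$. Apply Lemma \ref{lem:conc} at these $r$ points with $\tau=\chi/w-1=(w_+/w_-)^{\pm1}$. Then $\int\nu_\lambda=4\pi\chi$, so \eqref{gnu} and Lemma \ref{lem:split} give $\Pin(\ba)\ge(w_-/w_+)^2$.

To obtain \eqref{groups} we distinguish three possibilities.

(i) $k_J\le-1$. Since $k_j\ge-1$, we can partition $J$ into $-k_J$ sets $J_i$ with $k_{J_i}=-1$. Each of them has $1+\alpha_{J_i}=\alpha_{J_i}-k_{J_i}>0$. Adding $N$ empty sets, we get $w=w_-$.

(ii) $0\le k_J\le N-1$. We take $J$ and $N-1-k_J$ empty sets, and again $w=w_-$.

(iii) $k_J\ge N$. Then $0\le k_{J'}\le N-1$, and $1+\alpha_{J'}\ge k_{J'}\ge0$ by \eqref{kN}. We take $J'$ and $N-k_{J'}$ empty sets, omitting $J'$ if $1+\alpha_{J'}=0$. This gives $w=w_+$.

The statement about smooth metrics is part of Lemma \ref{lem:split}.
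\end{proof}

\section{The blow-up masses}\label{sec:mass}

Throughout this section $s=1/\sqrt\sigma$. For $\chi>0$ and $w\in\R$,
\begin{equation}\label{band}
|\chi-2w|\le\frac{1-s}{1+s}\,\chi\quad\Longleftrightarrow\quad w>0\ \text{ and }\ 4\pi\chi\in wI_\sigma .
\end{equation}
The definition of $\delta$ makes sense for all real vectors. We have $|x|+|y|=\max\{|x+y|,|x-y|\}$. Also, $(k_1+k_2,k_1-k_2)$ runs over all pairs of odd integers as $k\in\Z^2$ runs over the vectors with odd sum. Therefore
\begin{equation}\label{two}
\delta(\alpha,\chi-2-\alpha)=\min\big\{|\chi-2w|:\ w\in\Z\cup(\alpha+\Z)\big\}.
\end{equation}

We start with the first assertion of Theorem \ref{thm:mass}, and we assume that $m=\mu(\{0\})>0$. We pass to subsequences without relabeling.

Note that $\M(\alpha,\sigma)=\bigcap_{\sigma'>\sigma}\M(\alpha,\sigma')$. After restricting to a small disk, dilating and adding constants to $u_n$, we may therefore assume that
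\[
\overline B_2\subset\Omega,\qquad a\le K_n\le b,\qquad\sigma=b/a,\qquad\mu_n(B_2)\le M .
\]
If $m<4\pi(1+\alpha)$, we may also assume that $M<4\pi(1+\alpha)$. In $B_2$ we write
\begin{equation}\label{dec}
u_n(x)=h_n(x)+\frac1{2\pi}\int_{B_2}\log\frac4{|x-y|}\,d\mu_n(y),
\end{equation}
with $h_n$ harmonic. Since $h_n\le u_n$, the mean value property and Jensen's inequality give $h_n\le C_0$ in $B_{7/4}$. Put $\Lambda_n=C_0+1-h_n(0)\ge1$. By Harnack's inequality,
\begin{equation}\label{harn}
h_n\le C-c\Lambda_n,\qquad|\nabla h_n|\le C\Lambda_n\qquad\text{in }B_{3/2},
\end{equation}
with $c,C>0$ independent of $n$.

\subsection{A single cluster}

\begin{lemma}\label{lem:cluster}
Let $y_n\in B_1$ and $r_n>0$ with $r_n\Lambda_n\to0$. Assume either that $y_n=0$ for all $n$, in which case put $\alpha'=\alpha$, or that $r_n/|y_n|\to0$, in which case put $\alpha'=0$. If
\[
\mu_n\big(B_{\varepsilon r_n}(y_n)\big)\to m'>0\qquad\text{for every }\varepsilon\in(0,2],
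\]
then $m'\in wI_\sigma$ for some positive $w\in\Z\cup(\alpha'+\Z)$.
\end{lemma}

\begin{proof}
Let $\tilde\mu_n$ be the pull-back of $\mu_n$ to $B_2$ under $x\mapsto y_n+r_nx$. Put $\tilde K_n(x)=K_n(y_n+r_nx)$ and
\[
P_n(x)=-\frac1{2\pi}\int_{B_2}\log|x-y|\,d\tilde\mu_n(y),\qquad \chi_n=\frac{\tilde\mu_n(B_2)}{4\pi}\to\chi:=\frac{m'}{4\pi}.
\]
Then
\[
\tilde\mu_n=|x|^{2\alpha'}\tilde K_ne^{P_n+H_n}dx,
\]
where $H_n$ is harmonic in $B_2$ and continuous in $\overline B_2$. Up to a constant, $H_n$ is the sum of $h_n(y_n+r_nx)$, of the potential of the mass outside $B_{2r_n}(y_n)$ and, in the second case, of $2\alpha\log|y_n+r_nx|$. By \eqref{harn} and our assumptions, $|\nabla H_n|\le C$ in $B_1$. Since $P_n\ge-C$ in $B_1$, it follows that
\begin{equation}\label{small}
e^{H_n(0)}\le C\tilde\mu_n(B_1\setminus B_{1/2})\to0 .
\end{equation}

Fix an integer $l\ge0$ with $\chi-2-\alpha'+l>-1$, distinct points $q_1,\dots,q_l\in\partial B_3$ and a small $\eta>0$. On the plane consider the metric
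\[
g_n=\tfrac12\,|x|^{2\alpha'}e^{P_n+H_n(0)}\prod_{i=1}^l\Big(\frac{|x-q_i|}{3}\Big)^{2\eta-2}|dx|^2 .
\]
It is a conical metric on the sphere. It has order $\alpha'$ at the origin, order $\eta-1$ at each $q_i$, and order $\chi_n-2-\alpha'+l(1-\eta)$ at infinity. For $n$ large, the last order is bounded below by a number greater than $-1$.

The curvature $\hat K_n$ of $g_n$ vanishes outside $B_2$, and $\hat K_n\,dA_{g_n}=\frac12\tilde\mu_n$ in $B_2$. In $B_1$ we have $\hat K_n=\tilde K_ne^{O(|x|)}$, so that $\dist(\hat K_n,[a,b])\le C|x|\hat K_n$. Elsewhere we use $\dist(\hat K_n,[a,b])\le\hat K_n+a$. Thus
\begin{equation}\label{err}
\int\dist\big(\hat K_n,[a,b]\big)\,dA_{g_n}\le C\int_{B_2}|x|\,d\tilde\mu_n+a\int_{\R^2\setminus B_1}dA_{g_n}.
\end{equation}
The first term on the right tends to $0$ by assumption. Lemma \ref{lem:exp}, applied to the restriction of $\tilde\mu_n$ to $B_2\setminus B_{1/2}$, shows that $e^{P_n}$ is bounded in $L^1(B_{5/2}\setminus B_1)$. For $|x|\ge\frac52$ we have $e^{P_n}\le C|x|^{-2\chi_n}$. Hence the second term is at most $C_\eta e^{H_n(0)}$, which tends to $0$ by \eqref{small}.

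Now let $k_1+k_2$ be odd. We apply Theorem \ref{thm:angle} to $g_n$, and compare its orders with the integer vector $(k_1,-1,\dots,-1,k_2+l)$, which has odd sum. Letting $n\to\infty$ and then $\eta\to0$, we get
\[
1-|\alpha'-k_1|-|\chi-2-\alpha'-k_2|\le\frac{1-s}{1+s}\,\chi .
\]
The conclusion follows from \eqref{two} and \eqref{band}.
\end{proof}

Choose $R_n\to0$ such that $\mu_n(B_{R_n})\to m$. Then
\begin{equation}\label{noloss}
\mu_n(B_{R_n'}\setminus B_{R_n})\to0\qquad\text{whenever }R_n'\to0 .
\end{equation}
Along a subsequence, one of the following holds:
\begin{itemize}
\item[(I)] $m\ge4\pi(1+\alpha)$ and $\Lambda_n$ is bounded;
\item[(II)] $m\ge4\pi(1+\alpha)$ and $\Lambda_n\to+\infty$;
\item[(III)] $m\le M<4\pi(1+\alpha)$.
\end{itemize}
In cases (I) and (II) it is enough to show that $m\in wI_\sigma$ for some positive $w\in\Z\cup(\alpha+\Z)$. This is clear if $m>4\pi(1+\alpha)$. If $m=4\pi(1+\alpha)$ and $w\in\alpha+\Z$, then by \eqref{band} we can replace $w$ with the integer $1+\alpha-w$.

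\subsection{Case (I)}
By \eqref{noloss}, Lemma \ref{lem:cluster} applies with $y_n=0$, $r_n=\sqrt{R_n}$ and $m'=m$.

\subsection{Cases (II) and (III)}
Let $y\in B_1$ and $0<\rho\le|y|/4$. Call the disk $B_\rho(y)$ \emph{light} if $\mu_n(B_{2\rho}(y))\le2\pi$, and \emph{heavy} otherwise. By \eqref{dec} and \eqref{harn}, for $x\in B_\rho(y)$ we have
\[
u_n(x)\le C-c\Lambda_n+\frac M{2\pi}\log\frac4\rho+\frac1{2\pi}\int_{B_{2\rho}(y)}\log\frac{4\rho}{|x-y'|}\,d\mu_n(y').
\]
By Lemma \ref{lem:exp}, a light disk therefore satisfies
\begin{equation}\label{light}
\mu_n(B_\rho(y))\le Ce^{-c\Lambda_n}|y|^{2\alpha}\rho^{2-\frac M{2\pi}} .
\end{equation}

In case (II), let $\rho_n=\exp(-\sqrt{\Lambda_n})$ and $\ell(y)=1$. Cover $B_{R_n}\setminus B_{4\rho_n}$ by at most $C\rho_n^{-2}$ disks of radius $\rho_n$ centered in that set. By \eqref{light}, the light disks have total mass at most
\[
Ce^{-c\Lambda_n}\rho_n^{-2-\frac M{2\pi}}\to0 .
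\]

In case (III), let $\rho_n=\exp(-\sqrt{\Lambda_n+|\log R_n|})$ and $\ell(y)=|y|$. Cover $B_{R_n}\setminus\{0\}$ by disks $B_{\rho_n|y|}(y)$ centered in that set, with at most $C\rho_n^{-2}$ centers in each dyadic annulus. Since $2+2\alpha-\frac M{2\pi}>0$, we can sum \eqref{light} over the annuli. The light disks have total mass at most
\[
Ce^{-c\Lambda_n}R_n^{2+2\alpha-\frac M{2\pi}}\rho_n^{-\frac M{2\pi}}\to0 .
\]

In both cases we choose the covering so that the doubled disks have bounded overlap. The number of heavy disks is then bounded, and we may assume it to be constant. Let $y_n^1,\dots,y_n^L$ be their centers, together with the origin in case (II). We have shown that
\begin{equation}\label{heavy}
\mu_n\Big(B_{R_n}\setminus\bigcup_iB_{4\rho_n\ell(y^i_n)}(y_n^i)\Big)\to0 .
\end{equation}

We now group these points. In both cases $\Theta_n=(\rho_n\Lambda_n)^{-1}\to+\infty$. Along a subsequence, each of the quantities
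\[
\frac1{\log\Theta_n}\log\frac{|y_n^i-y_n^j|}{\rho_n\ell(y^i_n)},\qquad i\ne j,
\]
converges in $[-\infty,+\infty]$. Choose $\vartheta\in(0,1)$ different from all the limits, and put $r_n^i=\rho_n\Theta_n^\vartheta\,\ell(y_n^i)$. Then
\[
\frac{r_n^i\Lambda_n}{\ell(y_n^i)}\to0,\qquad\frac{\rho_n\ell(y_n^i)}{r_n^i}\to0,\qquad\frac{|y_n^i-y_n^j|}{r_n^i}\to0\ \text{ or }+\infty .
\]
If the last limit is $0$, then $r_n^i/r_n^j\to1$. So this condition defines an equivalence relation on the indices. Choose one representative in each class; in case (II), let the origin represent its own class.

For $n$ large, the disks $B_{2r_n^i}(y_n^i)$ around the representatives are disjoint. By \eqref{noloss} and \eqref{heavy}, along a subsequence there are numbers $m_i\ge0$ such that
\[
\mu_n\big(B_{\varepsilon r_n^i}(y_n^i)\big)\to m_i\ \text{ for every }\varepsilon\in(0,2],\qquad\sum m_i=m .
\]
Every representative other than the origin satisfies $r_n^i/|y_n^i|\to0$. By Lemma \ref{lem:cluster}, each positive $m_i$ belongs to some $w_iI_\sigma$ with $w_i>0$. All the $w_i$ are integers, except that the one attached to the origin in case (II) may lie in $\alpha+\Z$.

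Since $wI_\sigma+w'I_\sigma=(w+w')I_\sigma$, we obtain $m\in wI_\sigma$ for some $w>0$. Here $w\in\Z\cup(\alpha+\Z)$ in case (II), and $w\in\Z$ in case (III). This proves the first assertion of Theorem \ref{thm:mass}.

\subsection{All the masses occur}\label{sec:conv}
Let $m=4\pi\chi\in\M(\alpha,\sigma)$.

Assume first that $\chi>1+\alpha$. Then both entries of $\ba=(\alpha,\chi-2-\alpha)$ are greater than $-1$. By \eqref{band}, \eqref{two} and Theorem \ref{thm:pinch}, $\Pin(\ba)\ge1/\sigma$. A M\"obius transformation sends the two conical points to $0$ and $\infty$. We obtain solutions $u_n$ of \eqref{L} in $\R^2$ with mass $m$ and $1\le K_n\le\sigma+o(1)$. Replacing $u_n$ by $u_n(\lambda_nx)+2(1+\alpha)\log\lambda_n$, with $\lambda_n$ large enough, we get $\mu_n\rightharpoonup m\delta_0$.

If $\chi\le1+\alpha$, then $\chi=N(1+\tau)$ for an integer $N\ge1$ and some $\tau\in[s,\frac1s]$. Put a conical point of order $\alpha$ at the origin and $N$ points of order $0$ in $B_{1/n}\setminus\{0\}$. Outside $\overline\Omega$ put $l$ points of order $(\chi-2-\alpha)/l$, with $l$ so large that this order is greater than $-1$. Apply Lemma \ref{lem:conc} at the $N$ points of order $0$, with $\lambda=\lambda_n$ small enough. Restricting the metrics \eqref{gnu} to $\Omega$ and multiplying them by constants, we obtain the desired solutions.

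Finally, if $\sigma>1$, then $m$ is a limit of points of $\bigcup_{\sigma'<\sigma}\M(\alpha,\sigma')$. A diagonal argument gives $1\le K_n\le\sigma$. The proof of Theorem \ref{thm:mass} is complete. \qed

\begin{proof}[Proof of Corollary \ref{cor:entire}]
For the first assertion, apply Theorem \ref{thm:mass} to $u(nx)+2(1+\alpha)\log n$. For the second, let $m=4\pi\chi$ and $\sigma=b/a$. The inequality in \eqref{band} is strict, so $\Pin(\alpha,\chi-2-\alpha)>a/b$ by \eqref{two} and Theorem \ref{thm:pinch}. Hence there is a conical metric with these orders and $a\le K\le b$. It gives the required solution as in Section \ref{sec:conv}.
\end{proof}

\section{Remarks and open problem}\label{sec:rem}

\begin{remark}
If $\delta(\ba)>0$ and a metric attains $\Pin(\ba)$, then its curvature takes only the values $\inf K$ and $\sup K$, almost everywhere. Indeed, equality then holds in Lemma \ref{lem:int}, and \eqref{Pineq} gives $(A-1)(K-\kappa(A))=0$ almost everywhere. The set $\{A=1\}=\{t=0\}$ has measure zero, since $\nabla t$ and $\Delta_gt$ vanish almost everywhere on it, which is incompatible with \eqref{tineq}. In particular, the best constant is not attained by a metric of continuous curvature when $\delta(\ba)>0$.
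\end{remark}

\begin{remark}
In the proof of Theorem \ref{thm:pinch} for $D(\ba)\le1$, the conical points are moved only when Lemma \ref{lem:split} is used. If each set in \eqref{groups} has at most one element, then $\Pin(\ba)$ is approached for every choice of $p_1,\dots,p_d$. This happens for instance if $-1<\alpha_1\le\dots\le\alpha_d\le0$ and $\alpha_1<\alpha_2+\dots+\alpha_d$. In that case $k=(-1,0,\dots,0)$ and
\[
\Pin(\ba)=\Big(\frac{1+\alpha_1}{1+\alpha_2+\dots+\alpha_d}\Big)^2 .
\]
\end{remark}

For $d\le3$ the position of the points is irrelevant, by M\"obius invariance. For larger $d$ we do not know the answer to the following question.

\begin{problem}
What is the best pinching constant for general $\ba$ when $d\ge4$ and the points $p_1,\dots,p_d$ are prescribed?
\end{problem}

\section{An explicit example and a Harnack inequality on closed surfaces}\label{sec:ex}

When $b=4a$, the first two intervals $[6\pi,12\pi]$ and $[12\pi,24\pi]$ of $\M(0,4)$ touch. The following solutions show how the gap closes. For $c>0$ define on $\C$
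\[
e^{u_c(z)}=\begin{cases}
\dfrac{32c^2|z|^2}{(|z|^4+c^2|z^2-1|^2)^2},&\text{if }c|z^2-1|\le|z|^2,\\[3ex]
\dfrac{32c}{|z^2-1|\,(|z|^2+c|z^2-1|)^2},&\text{if }c|z^2-1|>|z|^2 .
\end{cases}
\]
Equivalently, $e^{u_c}=2e^{t-h(t)}|f'/f|^2$, where $f=c(1-z^{-2})$, $t=2\log|f|$, and $h$ is given by \eqref{h} with $\tau=\frac12$. Hence $-\Delta u_c=K_ce^{u_c}$, with $K_c=1$ in the first region and $K_c=\frac14$ in the second.

Since $u_c=-6\log|z|+O(1)$ at infinity, the mass is $12\pi$ for every $c$. As $c\to0$ it concentrates at the origin, in one bubble whose mass is the right endpoint of $I_4$. As $c\to+\infty$ it concentrates at $z=\pm1$, in two bubbles whose mass $6\pi$ is the left endpoint of $I_4$.

\medskip

When the gaps are open, they yield a classical Harnack inequality for $e^v$, with no continuity assumption on the potential. Let $S$ be a closed connected Riemannian surface, and consider the mean field equation
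\begin{equation}\label{MF}
-\Delta v=\rho\Big(\frac{Ke^v}{\int_SKe^v}-\frac1{|S|}\Big)\qquad\text{on }S .
\end{equation}

\begin{theorem}
Let $\rho>0$ and $\rho\notin\bigcup_{N\ge1}NI_{b/a}$. There is a constant $C=C(S,\rho,a,b)$ such that
\[
\sup_Sv-\inf_Sv\le C
\]
for every measurable $K$ satisfying \eqref{K} and every solution $v$ of \eqref{MF}. If $S$ is the round sphere and $\rho$ is interior to one of the intervals $NI_{b/a}$, no such constant exists.
\end{theorem}

\begin{proof}
Let $v_n$ be solutions with potentials $K_n$, normalized by $\int_SK_ne^{v_n}=\rho$. In an isothermal chart we subtract a fixed smooth function from $v_n$ and obtain \eqref{L} with $\alpha=0$. The potential is $K_n$ times a fixed smooth positive function, so \eqref{osc} holds at every point with $\sigma=b/a$.

By the Brezis--Merle alternative (\cite[Theorem 3]{BM}) and the connectedness of $S$, along a subsequence either $v_n$ is uniformly bounded above, or $K_ne^{v_n}$ converges to a finite sum of Dirac masses. In the second case Theorem \ref{thm:mass} gives $\rho\in\bigcup_NNI_{b/a}$, which is excluded. In the first case $\Delta v_n$ is bounded, and so is the oscillation of $v_n$.

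For the last assertion, apply Lemma \ref{lem:conc} with $W=1$, $r=N$ and $\tau=\frac\rho{4\pi N}-1$. For $\lambda$ small, $v=G\nu_\lambda$ solves \eqref{MF} with a multiple of $K_{\nu_\lambda}$ which satisfies \eqref{K}. Its oscillation is unbounded as $\lambda\to0$, because $\nu_\lambda$ concentrates.
\end{proof}

\section{Appendix}

\subsection{The Cauchy transform}

\begin{lemma}\label{lem:cauchy}
Let $N\ge0$ be an integer. Let $F\in L^1(\C)$ be locally bounded outside a finite set, with $F=O(|z|^{-N-3})$ at infinity.
\begin{itemize}
\item[(i)] If $F=O(|z-p|^\gamma)$ near $p$, with $\gamma>-2$, then $|\Ca F(z)|\le C(1+r^{\gamma+1}|\log r|)$ for $r=|z-p|$ small.
\item[(ii)] If $\int z^lF=0$ for $0\le l\le N-1$, then $\Ca F=O(|z|^{-N-1})$ at infinity.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix a small $r_0$. By scaling, the disk $\{|y-p|\le2r\}$ contributes $O(r^{\gamma+1})$ to $\Ca F(z)$. The annulus $\{2r<|y-p|<r_0\}$ contributes at most $C\int_{2r}^{r_0}t^\gamma\,dt$, and the rest of the plane contributes $O(1)$.

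(ii) The quotient $(z^N-y^N)/(z-y)$ is a polynomial of degree less than $N$ in $y$. Hence $z^N\Ca F=\Ca F_1$, where $F_1(y)=y^NF(y)$ is integrable and is $O(|y|^{-3})$ at infinity. The region $\{|y-z|>|z|/2\}$ contributes $O(|z|^{-1})$ to $\Ca F_1(z)$, and its complement contributes $O(|z|^{-2})$.
\end{proof}

\subsection{Subsolutions with logarithmic singularities}

\begin{lemma}\label{lem:int}
Let $g$ be a conical metric and $f\in L^\infty(\Sp)$. Let $Z$ be a nonempty finite set which contains the conical points. Assume that $U\in W^{2,2}_{loc}(\Sp\setminus Z)$ satisfies $\Delta_gU\ge f$, and that $U\le c_q\log\frac1{|\zeta|}+C$ in a coordinate $\zeta$ centered at each $q\in Z$. Then
\[
\int_{\Sp} f\,dA_g\le2\pi\sum_{q\in Z}c_q .
\]
If equality holds, then $\Delta_gU=f$ in $\Sp\setminus Z$.
\end{lemma}

\begin{proof}
Suppose that $\int f\,dA_g\ge2\pi\sum c_q$, and choose $c_q'\ge c_q$ with $\int f\,dA_g=2\pi\sum c'_q$. The measure $f\,dA_g-2\pi\sum c_q'\delta_q$ has total mass zero, so it is the Laplacian of a function $V$. The density of $f\,dA_g$ with respect to the round metric is in $L^p$ for some $p>1$. Hence $V=c_q'\log\frac1{|\zeta|}+O(1)$ near $q$.

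The function $U-V$ is subharmonic and bounded above on $\Sp\setminus Z$, and therefore constant. This forces $c_q'=c_q$ for all $q$, and $\Delta_gU=f$.
\end{proof}

\subsection{Exponential integrability}

The last lemma is a special case of \cite[Theorem 1]{BM}.

\begin{lemma}\label{lem:exp}
If $\nu$ is a positive measure of mass at most $2\pi$ on a disk $B$ of radius $R$, then
\[
\int_B\exp\Big(\frac1{2\pi}\int_B\log\frac{2R}{|x-y|}\,d\nu(y)\Big)dx\le4\pi R^2 .
\]
\end{lemma}

\begin{proof}
The logarithm is nonnegative, so we may assume that $\nu$ has mass $2\pi$. By Jensen's inequality, the integrand is at most $\frac1{2\pi}\int_B\frac{2R}{|x-y|}\,d\nu(y)$. It remains to note that $\int_B|x-y|^{-1}dx\le2\pi R$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} S. Baraket, F. Pacard, \emph{Construction of singular limits for a semilinear elliptic equation in dimension 2}, Calc. Var. Partial Differential Equations 6 (1998), 1--38.

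\bibitem{Ba} D. Bartolucci, \emph{On the best pinching constant of conformal metrics on $\Sp$ with one and two conical singularities}, J. Geom. Anal. 23 (2013), 855--877.

\bibitem{BC} D. Bartolucci, P. Cosentino, \emph{Sharp Harnack-type inequalities for conformal metrics on Riemann surfaces with positive Gaussian curvature and conical singularities}, arXiv:2611.41616.

\bibitem{BMo} D. Bartolucci, E. Montefusco, \emph{Blow-up analysis, existence and qualitative properties of solutions for the two-dimensional Emden--Fowler equation with singular potential}, Math. Methods Appl. Sci. 30 (2007), 2309--2327.

\bibitem{BT} D. Bartolucci, G. Tarantello, \emph{Liouville type equations with singular data and their applications to periodic multivortices for the electroweak theory}, Comm. Math. Phys. 229 (2002), 3--47.

\bibitem{Bi} I. Biswas, \emph{A criterion for the existence of a parabolic stable bundle of rank two over the projective line}, Internat. J. Math. 9 (1998), 523--533.

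\bibitem{dBP} M. de Borbon, D. Panov, \emph{Parabolic bundles and spherical metrics}, Proc. Amer. Math. Soc. 150 (2022), 5459--5472.

\bibitem{BLS} H. Brezis, Y.Y. Li, I. Shafrir, \emph{A sup+inf inequality for some nonlinear elliptic equations involving exponential nonlinearities}, J. Funct. Anal. 115 (1993), 344--358.

\bibitem{BM} H. Brezis, F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991), 1223--1253.

\bibitem{CLMP} E. Caglioti, P.-L. Lions, C. Marchioro, M. Pulvirenti, \emph{A special class of stationary flows for two-dimensional Euler equations: a statistical mechanics description}, Comm. Math. Phys. 143 (1992), 501--525.

\bibitem{CL} C.C. Chen, C.S. Lin, \emph{A sharp sup+inf inequality for a nonlinear elliptic equation in $\R^2$}, Comm. Anal. Geom. 6 (1998), 1--19.

\bibitem{Ch} X. Chen, \emph{Remarks on the existence of branch bubbles on the blowup analysis of equation $-\Delta u=e^{2u}$ in dimension two}, Comm. Anal. Geom. 7 (1999), 295--302.

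\bibitem{Co} P. Cosentino, \emph{A Harnack type inequality for singular Liouville type equations}, J. Funct. Anal. 289 (2025), 111003; arXiv:2407.21499.

\bibitem{LS} Y.Y. Li, I. Shafrir, \emph{Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two}, Indiana Univ. Math. J. 43 (1994), 1255--1270.

\bibitem{LT} F. Luo, G. Tian, \emph{Liouville equation and spherical convex polytopes}, Proc. Amer. Math. Soc. 116 (1992), 1119--1129.

\bibitem{MP1} G. Mondello, D. Panov, \emph{Spherical metrics with conical singularities on a 2-sphere: angle constraints}, Int. Math. Res. Not. (2016), 4937--4995.

\bibitem{MP2} G. Mondello, D. Panov, \emph{Spherical surfaces with conical points: systole inequality and moduli spaces with many connected components}, Geom. Funct. Anal. 29 (2019), 1110--1193.

\bibitem{Sh} I. Shafrir, \emph{A sup+inf inequality for the equation $-\Delta u=Ve^u$}, C. R. Acad. Sci. Paris S\'er. I Math. 315 (1992), 159--164.

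\bibitem{Spe} R. Sperb, \emph{Maximum Principles and Their Applications}, Academic Press, New York, 1981.

\bibitem{Ta} G. Tarantello, \emph{A quantization property for blow-up solutions of singular Liouville-type equations}, J. Funct. Anal. 219 (2005), 368--399.

\bibitem{Th} W.P. Thurston, \emph{The Geometry and Topology of Three-Manifolds}, lecture notes, Princeton University, 1978, Chapter 13.

\bibitem{Tr} M. Troyanov, \emph{Prescribing curvature on compact surfaces with conical singularities}, Trans. Amer. Math. Soc. 324 (1991), 793--821.

\bibitem{We} H.F. Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Rational Mech. Anal. 43 (1971), 319--320.

\end{thebibliography}

\end{document}
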